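\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Coro}[Thm]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\X}{\mathcal{X}}
\DeclareMathOperator{\supp}{supp}

\title{Smoothing and Relaxation of Large Solutions to the\\
Vlasov-Poisson-Landau System under Hydrodynamic Bounds}
\author{Claude}
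\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Vlasov-Poisson-Landau system with Coulomb collisions on $\T^3$, for any number of species with arbitrary masses and charges, and for data of any size. We assume only the hydrodynamic bounds: the mass, energy and entropy densities are bounded above and the mass densities are bounded below. We prove that all velocity moments are bounded uniformly in time and that the solution converges to the global Maxwellian faster than any power of $t$. After a time $T_*$, which depends only on the hydrodynamic bounds and on weighted $L\log L$ norms of the data, the same decay holds for every weighted derivative. No pointwise bound on the distribution is assumed. The main difficulty is that, under these hypotheses, acceleration by the electric field is exactly critical with respect to Coulomb friction.

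\paragraph{Keywords} Vlasov-Poisson-Landau system, large data, conditional regularity, convergence to equilibrium.
\end{abstract}

\tableofcontents

\section{Introduction}

\paragraph{Model and Equation.}
Let $F_a(t,x,v)$, $1\le a\le N$, be the distributions of $N$ species with masses $m_a>0$ and charges $e_a\in\R$, where $x\in\T^3=\R^3/\mathbb Z^3$ and $v\in\R^3$. The Vlasov-Poisson-Landau system reads
\begin{equation}\label{VPL}
\begin{aligned}
&\partial_tF_a+v\cdot\nabla_xF_a+\frac{e_a}{m_a}E\cdot\nabla_vF_a=Q_a,\\
&E=-\nabla_x\phi,\qquad -\Delta_x\phi=\varrho-\int_{\T^3}\varrho\,dx,\qquad \varrho=\sum_ae_a\int_{\R^3}F_a\,dv,
\end{aligned}
\end{equation}
with $\int\phi\,dx=0$ and $F_a|_{t=0}=F_{0,a}$. For constants $\nu_{aa'}=\nu_{a'a}>0$, the collision term is
\begin{equation}\label{Q}
Q_a=\sum_{a'}\frac{\nu_{aa'}}{m_a}\nabla_v\cdot\int_{\R^3}\Phi(v-v_*)\Big(\frac{F_{a'}(v_*)\nabla F_a(v)}{m_a}-\frac{F_a(v)\nabla F_{a'}(v_*)}{m_{a'}}\Big)dv_*,
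\end{equation}
where $\Phi(w)=|w|^{-1}(I-|w|^{-2}w\otimes w)$ is the Coulomb kernel. This includes the ion-electron plasma and the one-species plasma with a neutralizing background.

Close to a Maxwellian, global solutions were constructed by Guo \cite{Guo12} on the torus and by Strain and Zhu \cite{SZ} in $\R^3$; see \cite{CDL} for polynomial tails. Our starting point is the work of Deng \cite{Deng}, who proved for small solutions in $\R^3$ that they decay and, under moment assumptions, are smooth uniformly for large times. We ask what remains of these two conclusions far from equilibrium.

For large data, global regularity is open, and it is customary to assume that the mass, energy and entropy densities stay under control. For the Landau equation without a field and with moderately soft potentials, these hydrodynamic bounds imply smoothness \cite{GIMV,CSS,HS}; see \cite{IS} for the Boltzmann equation. For the Coulomb kernel, the criteria of \cite{HS,HST,SS,GHS} require a bound on the distribution in $L^\infty_xL^p_v$, with $p>3/2$ or $p=\infty$. The convergence theorem of Desvillettes and Villani \cite{DV} assumes that all moments and derivatives are bounded uniformly in time; see \cite{Li} for the Vlasov-Poisson-Boltzmann system, and the discussion in \cite{GH} of the gap between finite-time and uniform bounds. Much more is known for the spatially homogeneous equation with one species \cite{CDH,GS,Xu}; for several species see \cite{JWY}.

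We show that for \eqref{VPL} the hydrodynamic bounds alone give rapid convergence to equilibrium and, after a finite time, uniform bounds on all derivatives.

\paragraph{Notations.}
We write $\jb v=(1+|v|^2)^{1/2}$, and $\nabla=\nabla_v$. It is convenient to regard $F$ as one function of $z=(a,v)$, with $\int dz=\sum_a\int dv$. We write $m=m_a$, $e=e_a$, $F_*=F(z_*)$, $m_*=m_{a_*}$, $\nu=\nu_{aa_*}$, $w=v-v_*$, and
\[
\partial=m^{-1}\nabla,\qquad \xi=\partial\log F,\qquad |Y|^2_\Phi=Y\cdot\Phi(w)Y=\frac{|w\times Y|^2}{|w|^3}.
\]

(i) The weak form of \eqref{Q} and the entropy dissipation are
\begin{gather}
\int\psi Q\,dz=-\iint\nu FF_*\,\partial\psi\cdot\Phi(\xi-\xi_*)\,dzdz_*,\label{weak}\\
\fd(t,x)=\frac12\iint\nu FF_*|\xi-\xi_*|_\Phi^2\,dzdz_*,\qquad D(t)=\int_{\T^3}\fd\,dx.\notag
\end{gather}
We also write $Q=\nabla\cdot\J$ with $\J=A\nabla F-bF$, where
\[
A=\int\frac{\nu}{m^2}\Phi F_*\,dz_*,\qquad b=-\int\frac{2\nu}{mm_*}\frac{w}{|w|^3}F_*\,dz_*,\qquad -\nabla\cdot b=8\pi\sum_{a'}\frac{\nu_{aa'}}{m_am_{a'}}F_{a'}.
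\]
The coefficients $A$ and $b$ are bounded by constant multiples of
\[
\fa=\int|w|^{-1}F_*\,dz_*\qquad\text{and}\qquad \fb=\int|w|^{-2}F_*\,dz_*.
\]

(ii) For $P=(n_1,\dots,n_N,u,\Theta)$ with $n_a,\Theta>0$ and $u\in\R^3$, let
\[
\mu_P(z)=n_a\Big(\frac{m_a}{2\pi\Theta}\Big)^{3/2}\exp\Big(-\frac{m_a|v-u|^2}{2\Theta}\Big).
\]
The system conserves the mass of each species, the momentum $\iint mvF$, and the energy $\frac12\iint m|v|^2F+\frac12\|E\|_{L^2}^2$. Let $\mu=\mu_{P_\infty}$ be the global Maxwellian with the same invariants as $F$. Set
\[
H(t)=\iint\Big(F\log\frac F\mu-F+\mu\Big)dzdx+\frac{\|E\|^2_{L^2}}{2\Theta_\infty},\qquad M_k(t)=\iint\jb v^kF\,dzdx .
\]
Then $H\ge0$ and $H'=-D$.

\paragraph{Main results.}
By a \emph{solution} on $[0,T)$, $T\le\infty$, we mean a positive smooth solution of \eqref{VPL} all of whose derivatives decay rapidly in $v$, locally uniformly in $t\in[0,T)$. This assumption is only qualitative. The hydrodynamic bounds are
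\begin{equation}\label{H}
\int_{\R^3}F_a\,dv\ge\frac1K,\qquad \int_{\R^3}F_a\big(\jb v^2+\log_+F_a\big)dv\le K\qquad\text{for all }a,\ t,\ x.
\end{equation}
The data enter only through the numbers
\[
\mathcal I_k=\iint\jb v^kF_0(1+\log_+F_0)\,dzdx.
\]
A constant is called \emph{admissible} if it depends only on $N,m_a,e_a,\nu_{aa'},K$, on the indices in the statement, and on upper bounds for finitely many $\mathcal I_k$. In particular it depends neither on $T$ nor on any pointwise or derivative bound for $F$. All constants $C$, $c$, and those implicit in $\lesssim$ and $\approx$, are admissible. In Sections \ref{sec2} and \ref{sec3} they do not involve the $\mathcal I_k$.

\begin{Thm}\label{main1}
Let $F$ be a solution on $[0,T)$ satisfying \eqref{H}. For all $k,p\ge0$ there is an admissible $C$ such that, for $0\le t<T$,
\begin{equation}\label{decay}
M_k(t)\le C,\qquad H(t)+\|\jb v^k(F(t)-\mu)\|_{L^1}\le C(1+t)^{-p}.
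\end{equation}
\end{Thm}

The second theorem gives the smoothing estimates.

\begin{Thm}\label{main2}
Let $F$ be as in Theorem \ref{main1}. There is an admissible time $T_*$, independent of the indices below, with the following properties.

(1) For all $k,p\ge0$ and every multi-index $\alpha$ there is an admissible $C$ such that
\begin{equation}\label{smooth}
\|\jb v^k\partial^\alpha_{t,x,v}(F(t)-\mu)\|_{L^\infty}+\|\partial^\alpha_{t,x,v}E(t)\|_{L^\infty}\le C(1+t)^{-p},\qquad T_*\le t<T.
\end{equation}

(2) If in addition $F\le L$ for $t<\min\{T,T_*\}$, then for every $\tau>0$ the estimate \eqref{smooth} holds for $\tau\le t<T$, with $C$ depending also on $\tau$ and $L$.
\end{Thm}

Thus, after time $T_*$, no weighted derivative can blow up, in finite or infinite time, unless \eqref{H} fails. Part (2) is a large-data counterpart on the torus of \cite[Theorem 1.2]{Deng}. The results are conditional: we do not prove \eqref{H}, and we do not exclude a singularity before $T_*$.

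We now explain the proof. Coulomb friction needs a time $V^3$ to stop a particle of speed $V$. At time $t$, collisions therefore control only the speeds $V\ll t^{1/3}$. On the other hand, \eqref{H} gives a bounded field, which could produce speeds of order $t$. One has to prevent the plasma from storing energy in such a runaway tail.

We use weights that are functions of the particle energy $\frac m2|v|^2+e\phi$, in the spirit of the factor $e^{\pm\phi}$ in \cite{Guo12,Deng}. The field then acts only through $\partial_t\phi$, and the accessible speeds satisfy $V^2\lesssim\int_0^t\|\partial_t\phi\|_{L^\infty}$. In Section \ref{sec3} we show that $D$ controls the oscillation of the hydrodynamic fields. The argument follows Guo's proof of coercivity by compactness \cite{Guo02}, but needs neither smallness nor regularity. With the bound on the energy density it gives $\|\partial_t\phi\|_{L^\infty}\lesssim D^{1/3}$ on average in time, up to a logarithm. Since $D$ is integrable, this allows $V\approx t^{1/3}$ times a logarithm, just beyond the reach of collisions. The loss is recovered by the recursion \eqref{key} between dyadic times, which uses the dissipation twice: to limit the acceleration and to control the entropy.

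A second difficulty is that $F$ is not assumed bounded, while the weights of two species differ at the same velocity. This leaves the singularity $|v-v_*|^{-2}$ in the moment equation. We absorb it by adding localized entropies to the moments and using the stronger diffusion transverse to $v$.

Several tools are borrowed. Lemma \ref{lemD} is a multi-species variant of the entropy dissipation estimates of \cite{Des,CDH}. Truncated and localized entropies were combined with De Giorgi's method in \cite{GGIV,GIJV} for the homogeneous equation. The use of growing moment bounds in entropy methods is due to \cite{TV}.

Section \ref{sec2} contains the consequences of the entropy structure, and Section \ref{sec3} the macroscopic estimate. Theorems \ref{main1} and \ref{main2} are proved in Sections \ref{sec4} and \ref{sec5}. The Appendix states the linear results that we use.

\section{Preliminaries}\label{sec2}

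From now on $F$ is a solution satisfying \eqref{H}. The kernel of $\nabla_x\Delta_x^{-1}$ is $O(|x|^{-2})$ and annihilates constants. Moreover $\partial_t\phi=\Delta_x^{-1}\nabla_x\cdot\mathbf j$, where $\mathbf j=\int evF\,dz$. Hence
\begin{equation}\label{Ebound}
|\phi|+|E|+|\partial_t\phi|\lesssim1 .
\end{equation}
By Chebyshev's inequality there are $R_0,\kappa_b\ge1$ such that, at each $(t,x)$, every species has mass at least $1/(2K)$ in $\{|v|\le R_0,\ F\le\kappa_b\}$. Let $\varpi$ be the restriction of $F\,dz$ to this set, normalized to be a probability measure. Its density is bounded, so the covariance matrix of $v$ under $\varpi$ is comparable to $I$. It follows that
\begin{equation}\label{ell}
\int|w\times Y|^2d\varpi(z_*)\approx|Y|^2+|v\times Y|^2,\qquad v,Y\in\R^3 .
\end{equation}
It also follows that $\Theta_\infty\approx1$. Therefore $H(0)\lesssim1$ and $\int_0^TD\,dt\lesssim1$.

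We will use $\fa^2\lesssim\fb$. By the inequalities of Hardy and Sobolev, any $g(v)$ with $\|g\|_{L^2}\lesssim1$ satisfies
\begin{equation}\label{HS}
\sup_y\int\frac{g^2}{|v-y|^2}\,dv+\int\big(\fb g^2+|g|^{10/3}\big)dv\lesssim\int|\nabla g|^2dv .
\end{equation}

The first lemma compares $F$ with a local Maxwellian. It uses no moment beyond the second.

\begin{Lem}\label{lemD}
At every $(t,x)$,
\begin{equation}\label{Fisher}
\int\jb v^{-3}\big(|\nabla\sqrt F|^2+F^{5/3}\big)dz\lesssim1+\fd .
\end{equation}
There are $C_0$ and a measurable map $P(t,x)$ with values in $\K=\{n_a,\Theta\in[C_0^{-1},C_0],\ |u|\le C_0\}$ such that
\begin{equation}\label{Hell}
\int\jb v^{-1}\big(\sqrt F-\sqrt{\mu_P}\big)^2dz\lesssim\min\{1,\fd\}.
\end{equation}
\end{Lem}

\begin{proof}
{\bf Step 1.} Put $q=w\times(\xi-\xi_*)$. Restricting $z_*$ in the definition of $\fd$, we find
\begin{equation}\label{q}
\int\jb v^{-3}F\int|q|^2d\varpi_*\,dz+\iint|q|^2d\varpi d\varpi_*\lesssim\fd .
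\end{equation}
Let $y=v-\int v\,d\varpi$, $\xi'=\xi-\int\xi\,d\varpi$ and $G=\int y\otimes y\,d\varpi$. Then
\[
q=y\times\xi'+y_*\times\xi'_*-q_0,\qquad q_0=y\times\xi'_*+y_*\times\xi'.
\]
The function $q_0$ has mean zero in each variable, so it is orthogonal to the other two terms. Thus $q_0=O(\sqrt\fd)$ in $L^2(\varpi\otimes\varpi)$. Multiply $q_0$ by $(G^{-1}y_*)_i$ and integrate in $z_*$. With $\mathbf e_i$ the coordinate vectors, this shows that $\mathbf e_i\times\xi'$ is a linear function of $y$ up to $O(\sqrt\fd)$ in $L^2(\varpi)$. Since $\sum_i\mathbf e_i\times(\mathbf e_i\times\xi')=-2\xi'$, we get $\xi'=Ly+O(\sqrt\fd)$ for some matrix $L$.

Inserting this in $q_0$, we see that the bilinear map $y\times Ly_*+y_*\times Ly$ has coefficients $O(\sqrt\fd)$. This map vanishes exactly when $L$ is a multiple of $I$, as one sees by taking $y=y_*$. So $L$ is within $O(\sqrt\fd)$ of such a multiple. Consequently, if $\lambda\in\R$ and $\sigma\in\R^3$ minimize the $L^2(\varpi)$ norm of
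\[
\tilde\xi=\xi+\lambda v-\sigma,
\]
then $\int|\tilde\xi|^2d\varpi\lesssim\fd$. As $q=w\times(\tilde\xi-\tilde\xi_*)$, \eqref{ell} gives $|\tilde\xi|^2\lesssim\int|q|^2d\varpi_*+\jb v^2\fd$. By \eqref{q},
\begin{equation}\label{rel}
\int\jb v^{-3}F|\tilde\xi|^2dz\lesssim\fd .
\end{equation}

{\bf Step 2.} For a compactly supported vector field $\zeta$,
\[
\int mF(\lambda v-\sigma)\cdot\zeta\,dz=\int F\,\nabla\cdot\zeta\,dz+\int mF\tilde\xi\cdot\zeta\,dz .
\]
Let $\chi_R$ be a standard cutoff equal to $1$ on $B_R$, with $R\ge R_0$, and put $s=|\lambda|+|\sigma|$. We take $\zeta=\chi_R(\lambda v-\sigma)$ and then $\zeta=\chi_Rv$. Using \eqref{H} and \eqref{rel},
\[
cs^2\le3\lambda\int\chi_RF\,dz+Cs\big(R^{-2}+R^{3/2}\sqrt\fd\big),\qquad
c\le Cs+C\big(R^{-2}+R^{3/2}\sqrt\fd\big).
\]
The first inequality gives $s\lesssim1+\sqrt\fd$. With \eqref{rel}, this proves the gradient bound in \eqref{Fisher}. The other bound follows from Sobolev's inequality and $\int\jb v^{-3}F^{5/3}\lesssim\|\jb v^{-3/2}\sqrt F\|_{L^6}^2$. Choosing $R$ large, we also find $\fd_0>0$ such that $\fd\le\fd_0$ implies $\lambda\approx1$ and $|\sigma|\lesssim1$.

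{\bf Step 3.} Suppose $\fd\le\fd_0$. Fix a species and put $\omega=\exp(m(\sigma\cdot v-\lambda|v|^2/2))$ and $g=\sqrt{F/\omega}$. Then $\omega|\nabla g|^2=m^2F|\tilde\xi|^2/4$. For some $R\lesssim1$ we have
\[
\nabla\cdot(v\jb v^{-3}\omega)\le\big(-c\jb v^{-1}+C\1_{B_R}\big)\omega .
\]
Multiply by $(g-\bar g)^2$, where $\bar g$ is the mean of $g$ on $B_R$, and integrate by parts. By the Cauchy-Schwarz inequality and Poincar\'e's inequality on $B_R$,
\[
\int\jb v^{-1}(g-\bar g)^2\omega\,dv\lesssim\int\jb v^{-3}|\nabla g|^2\omega\,dv\lesssim\fd .
\]
Since $\int\jb v^{-1}F_a\,dv\approx1$, we have $\bar g\approx1$ after decreasing $\fd_0$. The functions $\bar g^2\omega$ define $\mu_P$. Where $\fd>\fd_0$, we take $P=P_\infty$, and \eqref{Hell} is trivial.
\end{proof}

We may assume $P_\infty\in\K$. We fix $\kappa_0\ge\kappa_b$ such that $\mu_P\le\kappa_0/2$ for all $P\in\K$. Note that for $P,P'\in\K$,
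\begin{equation}\label{Lip}
|\mu_P-\mu_{P'}|+|\sqrt{\mu_P}-\sqrt{\mu_{P'}}|\lesssim|P-P'|\exp(-c|v|^2).
\end{equation}

\begin{Coro}\label{corE}
At every $(t,x)$,
\begin{equation}\label{L1}
\int|F-\mu_P|\,dz\lesssim\min\{1,\fd^{1/2}\},\qquad\int\jb v|F-\mu_P|\,dz\lesssim\min\{1,\fd^{1/3}\}.
\end{equation}
For every $t$, every constant $\bar P\in\K$ and $0<s<1/2$,
\begin{align}
\|E\|_{L^2_x}^2&\lesssim\|P-\bar P\|^2_{L^2_x}+D,\label{E2}\\
\|\partial_t\phi\|_{L^\infty_x}&\lesssim s+\big(\|P-\bar P\|^2_{L^2_x}+D\big)^{1/3}\log^{2/3}(1/s).\label{phit}
\end{align}
\end{Coro}

\begin{proof}
Let $r=\sqrt F-\sqrt{\mu_P}$, so that $F-\mu_P=2r\sqrt{\mu_P}+r^2$. Interpolating \eqref{Hell} with $\int\jb v^2r^2\lesssim1$ gives $\int r^2\lesssim\fd^{2/3}$ and $\int\jb vr^2\lesssim\fd^{1/3}$. This proves \eqref{L1}, and \eqref{E2} follows from the Poisson equation.

The current $\mathbf j$ differs from a constant by $O(f)$, where $f=|P-\bar P|+\min\{1,\fd^{1/3}\}$. We have $f\lesssim1$ and $\int f^3dx\lesssim\|P-\bar P\|_{L^2}^2+D$. To get \eqref{phit}, split $\int|x-y|^{-2}f(y)\,dy$ at $|x-y|=s$ and use H\"older's inequality in the outer part.
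\end{proof}

Next we localize the $H$-theorem in velocity and in the size of $F$. Let $\Psi_\kappa(s)=s\log(s/\kappa)-s+\kappa$ for $s\ge\kappa$, and $\Psi_\kappa(s)=0$ otherwise.

\begin{Lem}\label{lemloc}
Let $0<\kappa\le2\kappa_0$, and let $\chi\in C_c^\infty(\R^3)$ satisfy $0\le\chi\le1$ and $|\nabla\chi|\le\ell$. Assume that $\kappa\ge\kappa_0$, or that $\chi=0$ on $B_{R_0}$. Put $\eta=\log_+(F/\kappa)$, $S=\{F>\kappa,\ v\in\supp\chi\}$ and
\[
\D=\iint_S\chi^2\jb v^{-3}\big(|\nabla\sqrt F|^2+|v\times\nabla\sqrt F|^2\big)dzdx .
\]
Then
\begin{equation}\label{loc}
\frac d{dt}\iint\chi^2\Psi_\kappa(F)\,dzdx+c\D\le C\iint_SF\Big((\kappa+\ell)(1+\eta)+\ell^2(1+\eta)^2\fa\Big)dzdx .
\end{equation}
\end{Lem}

\begin{proof}
Since $\Psi_\kappa(F)\le F\eta$, the field term is at most $C\ell\iint_SF\eta$. We treat the collision term at fixed $x$. Let $F^\sharp=(F-\kappa)_+$, $F^\flat=\min\{F,\kappa\}$ and $p=\partial\eta$. Then $Fp=\partial F^\sharp$ and $F(\xi-p)=\partial F^\flat$. With $\psi=\chi^2\eta$, formula \eqref{weak} gives $\int\psi Q\,dz=I_1+I_2+I_3$, where
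\begin{gather*}
I_1=-\iint\nu FF_*\chi^2p\cdot\Phi(p-p_*),\qquad I_2=-2\iint\nu FF_*\eta\chi\,\partial\chi\cdot\Phi(p-p_*),\\
I_3=\int\big(\chi^2\partial F^\sharp+2F\eta\chi\partial\chi\big)\cdot B^\flat,\qquad B^\flat=\int\nu\Phi\,(\partial F^\flat)_*\,dz_* .
\end{gather*}
As $F^\flat$ is bounded in $L^1\cap L^\infty$, we have $|B^\flat|\lesssim1$. Also $|\nabla\cdot B^\flat|\lesssim\kappa$. An integration by parts gives $I_3\lesssim(\kappa+\ell)\int_SF(1+\eta)$.

Set $\mathcal G=\frac12\iint\nu FF_*|\chi p-\chi_*p_*|_\Phi^2$. By symmetrization,
\[
I_1=-\mathcal G+\frac12\iint\nu(\chi-\chi_*)^2\,\partial F^\sharp\cdot\Phi\,(\partial F^\sharp)_* .
\]
We integrate by parts in both variables. The mixed derivatives $\nabla_v\nabla_{v_*}$ of $(\chi-\chi_*)^2\Phi$ are $O(\ell^2/|w|)$, and they vanish unless $v$ or $v_*$ lies in $\supp\chi$. Hence $I_1\le-\mathcal G+C\ell^2\int_SF\fa$.

In $I_2$ we write $\chi(p-p_*)=(\chi p-\chi_*p_*)+(\chi_*-\chi)p_*$. The first part contributes at most $\frac12\mathcal G+C\ell^2\int_SF\eta^2\fa$. In the second part we integrate by parts in $v_*$. Since $|\nabla_{v_*}((\chi_*-\chi)\Phi)|\lesssim\ell/|w|$, it contributes at most $C\ell^2\int_SF\eta\fa$.

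Finally, the assumption on $\kappa$ and $\chi$ implies that $\chi_*p_*=0$ for $\varpi$-almost every $z_*$. Restricting $\mathcal G$ to these $z_*$ and using \eqref{ell}, we obtain $\int\mathcal G\,dx\gtrsim\D$.
\end{proof}

This inequality yields a criterion for local boundedness with polynomial constants.

\begin{Lem}\label{lemDG}
There are $\epsilon_0,k_0>0$ with the following property. Let $0<\tau\le1$, $[t_0-\tau,t_0]\subset[0,T)$, $v_0\in\R^3$ and $0<\kappa\le\kappa_0$, where $\kappa=\kappa_0$ if $|v_0|\le R_0+2$. If
\[
\big|\{F>\kappa\}\cap\big([t_0-\tau,t_0]\times\T^3\times B_2(v_0)\big)\big|\le\epsilon_0\big(\kappa\tau/\jb{v_0}\big)^{k_0},
\]
with the measure summed over species, then $F\le2\kappa$ on $[t_0-\tau/2,t_0]\times\T^3\times B_1(v_0)$.
\end{Lem}

\begin{proof}
Put $\Lambda=2\kappa_0\jb{v_0}/(\kappa\tau)$. In this proof $\lesssim_n$ hides a factor $C^{n+1}\Lambda^C$. Define
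\begin{gather*}
\ell_n=(2-2^{-n})\kappa,\qquad \mathcal Q_n=\big[t_0-\tfrac\tau2(1+2^{-n}),t_0\big]\times\T^3\times B_{1+2^{-n}}(v_0),\\
S_n=\{F>\ell_n\}\cap\mathcal Q_n,\qquad U_n=\int_{S_n}\big(F+|\nabla\sqrt F|^2\big).
\end{gather*}
By \eqref{Fisher}, $U_0\lesssim\Lambda^3$. Apply \eqref{HS} to $\chi(\sqrt F-\sqrt{\ell_n})_+$, where $\chi$ is a velocity cutoff between $\mathcal Q_{n+1}$ and $\mathcal Q_n$. This gives
\begin{equation}\label{DGa}
\int_{S_{n+1}}\big((1+\fb)F+F^{5/3}\big)\lesssim_nU_n .
\end{equation}

The function $f=(F-\ell_{n+1})_+$ satisfies, in the sense of distributions,
\[
\Big(\partial_t+v\cdot\nabla_x+\frac emE\cdot\nabla\Big)f\le\nabla\cdot(A\nabla f-bf)-\ell_{n+1}\1_{F>\ell_{n+1}}\nabla\cdot b .
\]
Let $g$ be $f$ times a cutoff in $(t,v)$ between $\mathcal Q_{n+2}$ and $\mathcal Q_{n+1}$. Then $(\partial_t+v\cdot\nabla_x-\Delta_v)g\le\nabla\cdot B+R$, where
\[
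|B|+|R|\lesssim_n\Big((1+\fa)|\nabla F|+(1+\fb)F+\sum_{a'}F_{a'}\Big)\1_{S_{n+1}} .
\]
We have $(1+\fa)|\nabla F|\lesssim(1+\fb)F+|\nabla\sqrt F|^2$. If one species exceeds $\ell_{n+1}$ at a point, so does the largest one; hence the last term has integral $\lesssim\int_{S_{n+1}}F$. By \eqref{DGa}, $\|B\|_{L^1}+\|R\|_{L^1}\lesssim_nU_n$. Lemma \ref{Kol} and Chebyshev's inequality give
\begin{equation}\label{DGb}
|S_{n+2}|\lesssim_nU_n^{15/14}.
\end{equation}

Now use \eqref{loc} at level $\ell_{n+3}$, with cutoffs in $v$ and $t$ between $\mathcal Q_{n+3}$ and $\mathcal Q_{n+2}$. On $S_{n+2}$ we have $(1+\eta)^4\lesssim(F/\kappa)^{1/3}$. By H\"older's inequality and \eqref{DGa},
\begin{align*}
U_{n+3}&\lesssim_n\int_{S_{n+2}}F(1+\eta)^2(1+\fa)\\
&\lesssim_n\Big(\int_{S_{n+2}}(1+\fb)F\Big)^{1/2}\Big(\int_{S_{n+2}}F^{4/3}\Big)^{1/2}\lesssim_nU_n^{9/10}|S_{n+2}|^{1/10}.
\end{align*}
This gives both $U_3\le C\Lambda^C|S_0|^{1/10}$ and, by \eqref{DGb}, $U_{n+3}\lesssim_nU_n^{1+1/140}$. If $|S_0|$ is below a sufficiently large negative power of $\Lambda$, it follows that $U_{3n}\to0$. This proves the lemma.
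\end{proof}

\section{Macroscopic Estimate}\label{sec3}

For a time interval $I$, let $P_I\in\K$ be the mean of $P$ over $I\times\T^3$, and put
\[
X(I)=\int_I\int_{\T^3}|P-P_I|^2dxdt,\qquad X_n=X([n,n+2]).
\]
We measure the distance to an arbitrary global Maxwellian, and not to $\mu$, because part of the energy may still sit in a far tail. Write $h_j=H(2^j)$. For $j\ge3$ with $2^{j+2}<T$, set
\begin{equation}\label{delta}
\delta_j=h_{j-1}-h_{j+2}+\exp(-2^j/16).
\end{equation}

\begin{Thm}\label{macro}
For $j\ge3$ with $2^{j+2}<T$,
\[
\sum_{2^j\le n\le2^{j+1}}X_n\lesssim\delta_j,\qquad\int_{2^j}^{2^{j+1}}\|\partial_t\phi\|_{L^\infty}dt\lesssim2^{-j}+j^{2/3}2^{2j/3}\delta_j^{1/3}.
\]
\end{Thm}

The proof requires some preparation. The quotients $(\mu_P-\mu_{P'})/|P-P'|$, for $P\ne P'$ in $\K$, lie in a compact subset of $L^2(\{|v|<1/2\},dz)$ that does not contain $0$. So there are finitely many smooth functions $\zeta_i(z)$, compactly supported in $\{|v|<1/2\}$, such that
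\begin{equation}\label{tests}
|P-P'|\lesssim\sum_i\Big|\int\zeta_i(\mu_P-\mu_{P'})\,dz\Big|,\qquad P,P'\in\K.
\end{equation}
We also note that the Cauchy-Schwarz inequality gives
\begin{equation}\label{flux}
\int\frac{|\J|^2}{F\fa}\,dz\lesssim\fd .
\end{equation}

\begin{Lem}\label{rigid}
Let $\gamma_a,\sigma,\lambda,\phi,\nabla_x\phi\in L^2(I\times\T^3)$. Let $\sigma',\lambda'$ be bounded, with $\lambda'$ either constant or equal to $\lambda$. Suppose that, for all $a$ and all $v$ in a ball,
\begin{equation}\label{poly}
(\partial_t+v\cdot\nabla_x)\Big(\gamma_a+m_a\big(\sigma\cdot v-\tfrac12\lambda|v|^2\big)\Big)=-e_a\nabla_x\phi\cdot(\lambda'v-\sigma').
\end{equation}
Then $\lambda$ and $\sigma$ are constant, and $\gamma_a+e_a\lambda'\phi$ is independent of $x$. If $\phi=0$, then $\gamma_a$ is constant.
\end{Lem}

\begin{proof}
We compare powers of $v$. The cubic terms give $\nabla_x\lambda=0$. The quadratic terms give $\nabla_x\sigma+(\nabla_x\sigma)^T=(\partial_t\lambda)I$. Averaging in $x$ shows that $\partial_t\lambda=0$, and then Fourier series show that $\nabla_x\sigma=0$. The linear terms give $m_a\partial_t\sigma+\nabla_x(\gamma_a+e_a\lambda'\phi)=0$, and averaging shows that $\partial_t\sigma=0$. The remaining term is $\partial_t\gamma_a=e_a\nabla_x\phi\cdot\sigma'$.
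\end{proof}

\begin{Lem}\label{compact}
Let $F^l$ be solutions on $[-2,3]$ satisfying \eqref{H}, with $\int_{-2}^3D^l\,dt\to0$. Along a subsequence, $P^l\to P^0$ in $L^2$ and $F^l\to\mu_{P^0}$ in $L^1$, for a constant $P^0\in\K$.
\end{Lem}

\begin{proof}
Locally in $v$, $F^l$ is bounded in $L^{5/3}$ by \eqref{Fisher}, and $\fa^l$ is bounded in $L^\infty_{t,x}L^{14/5}_v$ by Minkowski's inequality. Since $\frac35+\frac5{14}<1$, \eqref{flux} shows that $\J^l\to0$ in $L^p_{loc}$ for some $p>1$. By \eqref{Ebound} and Lemma \ref{aver}, the averages $\int\zeta_iF^l\,dz$ converge in measure along a subsequence. By \eqref{L1} and \eqref{tests}, $P^l$ converges in measure, hence in $L^2$, to some $P^0(t,x)\in\K$. Thus $F^l\to\mu_{P^0}$ in $L^1$, the fields converge in $L^2$, and $\mu_{P^0}$ solves \eqref{VPL} with right-hand side zero.

Locally in $v$, $\mu_{P^0}$ is bounded above and below and $(\partial_t+v\cdot\nabla_x)\mu_{P^0}$ is bounded. So the chain rule applies to $\log\mu_{P^0}=\gamma_a+m_a(\sigma\cdot v-\frac12\lambda|v|^2)$. It gives \eqref{poly} with $\lambda'=\lambda>0$ and $\sigma'=\sigma$. By Lemma \ref{rigid}, $n_a=C_a(t)\exp(-e_a\lambda\phi)$ with $C_a>0$. As $\phi$ has mean zero, the Poisson equation yields
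\[
\int|\nabla_x\phi|^2dx=\sum_aC_a(t)\int e_a\phi\big(\exp(-\lambda e_a\phi)-1\big)dx\le0 .
\]
Hence $\phi=0$, and $P^0$ is constant.
\end{proof}

\begin{Lem}\label{coerc}
For every $\theta>0$ there is $C_\theta$ such that, whenever $[n-2,n+3]\subset[0,T)$,
\[
X_n\le\theta X([n-1,n+3])+C_\theta\int_{n-2}^{n+3}D\,dt .
\]
\end{Lem}

\begin{proof}
Suppose not. After translating in time, we have solutions $F^l$ on $[-2,3]$, satisfying \eqref{H} with the same $K$, such that
\begin{equation}\label{contra}
X^l([0,2])>\theta\epsilon_l^2+l\int_{-2}^3D^l\,dt,\qquad\epsilon_l^2=X^l(I),\quad I=[-1,3].
\end{equation}
Since $X^l([0,2])\le\epsilon_l^2\lesssim1$, we have $\epsilon_l>0$ and $\int D^l=o(\epsilon_l^2)$. Lemma \ref{compact} applies. In particular $|\{F^l>\kappa_0\}|\to0$, and Lemma \ref{lemDG} gives $F^l\le2\kappa_0$ on $I\times\T^3\times B_1$ for large $l$. So $F^l$ and $\fa^l$ are bounded on $\Omega=I\times\T^3\times B_{1/2}$.

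Let $\bar P^l=P^l_I$ and
\[
p^l=(P^l-\bar P^l)/\epsilon_l,\qquad g^l=(F^l-\mu_{\bar P^l})/\epsilon_l .
\]
Then $p^l$ has mean zero and $L^2$ norm one. We may assume $p^l\rightharpoonup p$. Because $F^l$ is bounded on $\Omega$, \eqref{Hell} gives
\begin{equation}\label{gl}
g^l-(\mu_{P^l}-\mu_{\bar P^l})/\epsilon_l\to0\quad\text{in }L^2(\Omega).
\end{equation}
The difference quotient here equals $p^l\cdot\int_0^1\nabla_P\mu_{\bar P^l+s(P^l-\bar P^l)}\,ds$, and the integral converges boundedly in measure to $\nabla_P\mu_{P^0}$. Therefore
\[
g^l\rightharpoonup g=p\cdot\nabla_P\mu_{P^0}=\mu_{P^0}\Big(\gamma_a+m_a\big(\sigma\cdot v-\tfrac12\lambda|v|^2\big)\Big),
\]
where $(\gamma_a,\sigma,\lambda)$ is an invertible linear function of $p$. The equation for $g^l$ is
\begin{equation}\label{geq}
(\partial_t+v\cdot\nabla_x)g^l=\nabla\cdot\Big(\frac{\J^l}{\epsilon_l}-\frac em\frac{E^l}{\epsilon_l}F^l\Big).
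\end{equation}
By \eqref{flux}, $\J^l/\epsilon_l\to0$ in $L^2(\Omega)$. By \eqref{L1}, $E^l/\epsilon_l\rightharpoonup-\nabla_x\tilde\phi$ in $L^2$. Here $\tilde\phi$ is the potential of mean zero generated by $\sum_ae_a\tilde n_a$, and $\tilde n_a=\int_{\R^3}g_a\,dv$ are the density components of $p$.

The limit of \eqref{geq} is \eqref{poly} for $\tilde\phi$, with $\lambda'=1/\Theta^0$ and $\sigma'=u^0/\Theta^0$. By Lemma \ref{rigid}, $\tilde n_a+e_an_a^0\lambda'\tilde\phi$ is independent of $x$. Hence
\[
\int|\nabla_x\tilde\phi|^2dx=-\lambda'\sum_ae_a^2n_a^0\int\tilde\phi^2dx,
\]
and $\tilde\phi=0$. So $p$ is constant, and $p=0$ since its mean is zero.

We have shown that $g^l\rightharpoonup0$. By \eqref{geq} and Lemma \ref{aver}, $\int\zeta_ig^l\,dz\to0$ strongly in $L^2([0,2]\times\T^3)$. By \eqref{gl} and \eqref{tests}, $p^l\to0$ in the same space. Thus $X^l([0,2])=o(\epsilon_l^2)$, which contradicts \eqref{contra}.
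\end{proof}

\begin{proof}[Proof of Theorem \ref{macro}]
Comparing means on overlapping intervals gives $X([n-1,n+3])\lesssim X_{n-1}+X_n+X_{n+1}$. Choosing $\theta$ small in Lemma \ref{coerc},
\[
X_n\le\tfrac16(X_{n-1}+X_n+X_{n+1})+C\int_{n-2}^{n+3}D\,dt .
\]
So the sum of $X_n$ over a range of integers is at most half the sum over the range enlarged by one on each side, plus a dissipation term. Start from $[2^j,2^{j+1}]$ and iterate $2^{j-2}$ times. All times involved lie in $[2^{j-1},2^{j+2}]$, and each $X_n\lesssim1$. We obtain
\[
\sum_{2^j\le n\le2^{j+1}}X_n\lesssim h_{j-1}-h_{j+2}+2^j2^{-2^{j-2}}\lesssim\delta_j .
\]
For the second estimate, use \eqref{phit} on $[n,n+1]$ with $\bar P=P_{[n,n+2]}$ and $s=4^{-j}$, and apply H\"older's inequality in time.
\end{proof}

\section{Large Time Decay}\label{sec4}

We first show that, apart from a linear term in $t$, the moments can grow only through $\partial_t\phi$.

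\begin{Thm}\label{moments}
For $k\ge4$ and $0\le t<T$,
\[
M_k(t)\lesssim1+t+\Big(\int_0^t\|\partial_t\phi\|_{L^\infty}\,ds\Big)^{(k-2)/2}.
\]
\end{Thm}

\begin{proof}
For $V\in\{1,2,4,\dots\}$ let $\Omega_V=\{V\le\jb v<2V\}$, and define
\[
\M_V=\iint_{\Omega_V}F\,dzdx,\qquad
\N_V=\int_{\T^3}\Big(V^{-3/2}\sup_y\int_{\Omega_V}\frac{F\,dz}{|v-y|^2}+V^{-3}\int_{\Omega_V}F^{5/3}dz\Big)dx .
\]
Write $\M_V^+=\M_{V/2}+\M_V+\M_{2V}$, and define $\N_V^+$ in the same way. By \eqref{Fisher} and \eqref{HS},
\begin{equation}\label{lowV}
\N_V\le C_V(1+D).
\end{equation}

{\bf Step 1. Moments of the particle energy.}
Let $\E=c_0+|v|^2+2e\phi/m$, with $c_0\lesssim1$ so large that $\E\ge\jb v^2$. Let $\psi=m\E^{k/2}$. Since
\[
\Big(\partial_t+v\cdot\nabla_x+\frac emE\cdot\nabla\Big)\E=\frac{2e}m\partial_t\phi,
\]
the transport terms contribute at most $C\|\partial_t\phi\|_{L^\infty}M_{k-2}$ to $\frac d{dt}\iint\psi F$. Integrating by parts in \eqref{weak}, we have $\int\psi Q\,dz=\iint\nu FF_*L(z,z_*)\,dzdz_*$, where
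\[
L(z,z_*)=k\E^{k/2-1}\bigg[\frac1m\Big(\frac2{|w|}+(k-2)\frac{|v\times v_*|^2}{\E|w|^3}\Big)-2\Big(\frac1m+\frac1{m_*}\Big)\frac{w\cdot v}{|w|^3}\bigg].
\]
We fix a small $\epsilon>0$, depending on $k$ and the masses, and distinguish three regions.

If $\jb{v_*}<\epsilon\jb v$, the bracket equals $(-2/m_*+O(\epsilon))/|v|$. By the lower bound on the mass in $B_{R_0}$, this region contributes at most $-cM_{k-3}+C$.

If $\jb v<\epsilon\jb{v_*}$, then $|L|\lesssim\jb v^{k-2}\jb{v_*}^{-1}$. By \eqref{H}, this region contributes at most $CM_{k-5}$.

The remaining region is symmetric in $z,z_*$, and there $\jb v\approx\jb{v_*}$. The vector $\partial\psi=k\E^{k/2-1}v$ satisfies $|\partial\psi-(\partial\psi)_*|\lesssim\jb v^{k-2}|w|+\jb v^{k-3}$; the last term comes from the dependence of $\E$ on the species. Hence
\[
|L(z,z_*)+L(z_*,z)|\lesssim\frac{\jb v^{k-2}}{|w|}+\frac{\jb v^{k-3}}{|w|^2}\lesssim\jb v^{k-3/2}+\frac{\jb v^{k-5/2}}{|w|^2}.
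\]
At each $x$, the mass of $F_*$ in $\{\jb{v_*}\gtrsim V\}$ is $O(V^{-2})$ by \eqref{H}. Altogether,
\begin{equation}\label{step1}
\frac d{dt}\iint\psi F+cM_{k-3}\le C\|\partial_t\phi\|_{L^\infty}M_{k-2}+C+C\sum_V\big(V^{k-7/2}\M_V+V^{k-3}\N_V\big).
\end{equation}

{\bf Step 2. An anisotropic Hardy inequality.}
If $g$ is supported in $\{V/2\le\jb v\le4V\}$ and $V$ is large, then
\begin{equation}\label{aniso}
\sup_y\int\frac{g^2\,dv}{|v-y|^2}\lesssim V^{-3/2}\int\big(|\nabla g|^2+|v\times\nabla g|^2\big)dv+V^{1/2}\int g^2dv .
\end{equation}
Only the part $|v-y|<1$ needs a proof, so we may assume $|y|\approx V$. Let $g_1$ be $g$ times a standard cutoff between $B_1(y)$ and $B_2(y)$. Use coordinates $v-y=(s',s_3)$, with the third axis along $y$, and let $(\vartheta',\vartheta_3)$ be the dual variables. We have $|s|^{-2}\le|s'|^{-3/2}|s_3|^{-1/2}$. By \eqref{fracH} in $\R^2$ and in $\R$,
\[
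\int\frac{g_1^2}{|s|^2}\lesssim\int|\vartheta'|^{3/2}|\vartheta_3|^{1/2}|\widehat{g_1}|^2\lesssim V^{-3/2}\int\big(V^2|\nabla_{s'}g_1|^2+|\partial_{s_3}g_1|^2\big).
\]
On $B_2(y)$ we have $V|\nabla_{s'}g|\lesssim|y\times\nabla g|\lesssim|v\times\nabla g|+|\nabla g|$. This proves \eqref{aniso}.

{\bf Step 3. Entropy on dyadic shells.}
For $V\ge V_0$, with $V_0$ large, choose a radial cutoff $\chi_V$ that equals $1$ on $\Omega_V$, is supported in $\{V/2<\jb v<4V\}$, and satisfies $|\nabla\chi_V|\lesssim1/V$. We apply Lemma \ref{lemloc} with $\chi=\chi_V$ and $\kappa=V^{-k}$. Denote the entropy and the dissipation in \eqref{loc} by $\mathcal H_V\ge0$ and $\D_V$.

Let $g=\chi_V(\sqrt F-\sqrt\kappa)_+$. Then $F\le2g^2+2\kappa$ on $\Omega_V$, and
\[
\iint\big(|\nabla g|^2+|v\times\nabla g|^2\big)\lesssim V^3\D_V+\M_V^+ .
\]
By \eqref{aniso} and \eqref{HS},
\begin{equation}\label{ND}
\N_V\lesssim\D_V+V^{-1}\M_V^++V^{-k}.
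\end{equation}
To bound the right-hand side of \eqref{loc}, split $\fa$ at $\jb{v_*}=V/4$. On $\supp\chi_V$, the inner part is $O(1)$, and the outer part is generated by a mass $O(V^{-2})$. Using $(1+\eta)^2|w|^{-1}\le(1+\eta)^4+|w|^{-2}$, we get
\[
\iint_SF(1+\eta)^2\fa\lesssim\iint_SF(1+\eta)^4+V^{-1/2}\N_V^+ .
\]
Considering separately $F\le V^6$ and $F>V^6$, we also have $F(1+\eta)^4\lesssim V^{1/4}F+V^{-3}F^{5/3}$. Thus \eqref{loc} and \eqref{ND} give
\begin{equation}\label{step3}
\frac d{dt}\mathcal H_V+c\N_V\le C\big(V^{-3/4}\M_V^++V^{-1}\N_V^++V^{-k}\big).
\end{equation}

{\bf Step 4.}
Define
\[
\mathcal L=\iint\psi F\,dzdx+\sum_{V\ge V_0}V^{k-5/2}\mathcal H_V .
\]
All the series here converge by the rapid decay of $F$. We have $M_k\lesssim\mathcal L$ and $\mathcal L(0)\lesssim\mathcal I_k$. Add \eqref{step1} and the sum of $V^{k-5/2}$ times \eqref{step3}. The error terms are bounded by
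\[
C+C\sum_V\big(V^{k-13/4}\M_V+V^{k-3}\N_V\big).
\]
For large $V$ they are absorbed by $cM_{k-3}+c\sum_{V\ge V_0}V^{k-5/2}\N_V$. For the other $V$ we use \eqref{lowV}. Interpolating $M_{k-2}$ between $M_2\lesssim1$ and $M_k$, we arrive at
\[
\mathcal L'\lesssim\|\partial_t\phi\|_{L^\infty}\mathcal L^{1-\frac2{k-2}}+1+D .
\]
Integrate in time, take the supremum over $[0,t]$, and apply Young's inequality. Since $\int D\lesssim1$, the theorem follows.
\end{proof}

We now combine Theorems \ref{macro} and \ref{moments}. Extend \eqref{delta} by $\delta_0=\delta_1=\delta_2=1$, and put
\[
\Delta_j=\sum_{i=0}^j2^{-2(j-i)/3}\delta_i .
\]
Then $\delta_j\le\Delta_j\lesssim1$ and $\Delta_j\ge2^{-2j/3}$.

\begin{Lem}\label{lemkey}
For every $\epsilon\in(0,1)$ and all $j\ge3$ with $2^{j+2}<T$,
\begin{equation}\label{key}
h_{j+1}\le C_\epsilon\big(j\Delta_j^{1/2}\delta_j\big)^{1-\epsilon}.
\end{equation}
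\end{Lem}

\begin{proof}
By Theorem \ref{macro}, \eqref{Ebound} and H\"older's inequality,
\[
\int_0^{2^{j+1}}\|\partial_t\phi\|_{L^\infty}dt\lesssim j^{2/3}\sum_{i\le j}2^{2i/3}\delta_i^{1/3}\lesssim W^2,\qquad\text{where }W^3=j2^j\Delta_j^{1/2}.
\]
Since $W^6\ge2^j$, Theorem \ref{moments} gives $M_k(t)\lesssim W^{k-2}$ for $k\ge8$ and $t\le2^{j+1}$.

By Theorem \ref{macro} there is an interval $I=[n,n+2]\subset[2^j,2^{j+1}]$ with
\[
Y:=X(I)+\int_ID\,dt\lesssim2^{-j}\delta_j .
\]
In the rest of the proof, integrals are over $I\times\T^3$ and $z$. Let $r=\sqrt F-\sqrt{\mu_{P_I}}$. By \eqref{Hell} and \eqref{Lip}, $\int\jb v^{-1}r^2\lesssim Y$. Also $\int\jb v^kr^2\lesssim W^{k-2}$ and $\int\jb v^2r^2\lesssim1$. By interpolation,
\[
\int\jb v^2r^2\lesssim\omega:=\min\{1,YW^3\}^{\frac{k-2}{k+1}}.
\]
By \eqref{E2}, $\int_I\|E\|_{L^2}^2dt\lesssim Y\lesssim\omega$. So the masses, momentum and energy of $\mu_{P_I}$ differ from the conserved ones by $O(\sqrt\omega)$. These quantities determine a point of $\K$ in a Lipschitz way. Hence $|P_I-P_\infty|\lesssim\sqrt\omega$, and
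\begin{equation}\label{omega}
\int\jb v^2(\sqrt F-\sqrt\mu)^2\lesssim\omega .
\end{equation}
The inequality $s\log s-s+1\lesssim(\sqrt s-1)^2(1+\log_+s)$ gives
\[
F\log\frac F\mu-F+\mu\lesssim(\sqrt F-\sqrt\mu)^2\big(\jb v^2+\log_+F\big).
\]
Considering separately $F\le\jb v^6$ and $F>\jb v^6$, and using \eqref{Fisher}, we have
\[
\int(\sqrt F-\sqrt\mu)^2\log_+^kF\lesssim\int F\log_+^kF\lesssim\int\big(\jb vF+\jb v^{-3}F^{5/3}\big)\lesssim1 .
\]
H\"older's inequality and \eqref{omega} now give $\int_IH\,dt\lesssim\omega^{1-1/k}$. Since $H$ is nonincreasing and $YW^3\lesssim j\Delta_j^{1/2}\delta_j$, we obtain \eqref{key} by taking $k$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
We use \eqref{key} only when $2^{j+2}<T$. The resulting bounds on $h_j$ extend to all $j$ with $2^j<T$ because $H$ is nonincreasing. Bounded values of $j$ are covered by $H\lesssim1$.

{\bf Step 1. Logarithmic decay.}
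Suppose $h_j\lesssim j^{-p}$ for some $p\ge0$; this holds for $p=0$. By telescoping, for large $J$,
\[
\sum_{j=J}^{2J}\Delta_j\lesssim\sum_{J/2\le i\le2J}\delta_i+2^{-J/3}\lesssim J^{-p}.
\]
So $\Delta_j\lesssim J^{-p-1}$ for some $j\in[J,2J]$. By \eqref{key} with $\epsilon=1/10$,
\[
h_{2J+1}\le h_{j+1}\lesssim\big(J^{1-\frac32(p+1)}\big)^{9/10}\le J^{-p-9/20}.
\]
After finitely many repetitions, $h_j\lesssim j^{-4}$. Hence also $\Delta_j\lesssim j^{-4}$.

{\bf Step 2. A first algebraic rate.}
Now $j\Delta_j^{3/2}\lesssim\Delta_j^{5/4}$, so \eqref{key} gives $h_{j+1}\lesssim\Delta_j^{9/8}\lesssim j^{-1/2}\Delta_j$. Since $\Delta_{j-1}\lesssim\Delta_j$ and $\Delta_j\ge2^{-2j/3}$,
\[
\delta_{j+1}\le h_j+\exp(-2^{j+1}/16)\lesssim j^{-1/2}\Delta_j .
\]
Therefore $\Delta_{j+1}=2^{-2/3}\Delta_j+\delta_{j+1}\le(2^{-2/3}+Cj^{-1/2})\Delta_j$. It follows that $\Delta_j\lesssim2^{-j/2}$.

{\bf Step 3. All algebraic rates.}
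For every $\epsilon\in(0,1)$, \eqref{key} now gives
\[
h_{j+1}\le C_\epsilon\Big(2^{-j/5}\big(h_{j-1}+\exp(-2^j/16)\big)\Big)^{1-\epsilon}.
\]
If $h_j\lesssim2^{-pj}$, a small $\epsilon$ yields $h_j\lesssim2^{-(p+1/6)j}$. Thus $H(t)\lesssim(1+t)^{-p}$ for every $p$. By the Csisz\'ar-Kullback inequality, the same holds for $\|F(t)-\mu\|_{L^1}$.

{\bf Step 4.}
Let $\mathbf j_\infty=\int ev\mu\,dz$. By \eqref{H}, $\mathbf j$ is bounded and $\|\mathbf j-\mathbf j_\infty\|_{L^1}\lesssim\|F-\mu\|_{L^1}^{1/2}$. Hence
\[
\|\partial_t\phi\|_{L^\infty}\lesssim\|\mathbf j-\mathbf j_\infty\|_{L^4}\lesssim\|F-\mu\|_{L^1}^{1/8},
\]
which is integrable in time. Theorem \ref{moments} gives $M_{2k}(t)\lesssim1+t$ for every $k$. Finally,
\[
\|\jb v^k(F-\mu)\|_{L^1}\lesssim\|F-\mu\|_{L^1}^{1/2}(1+M_{2k})^{1/2}
\]
decays faster than any power of $t$. In particular $M_k$ is bounded, and \eqref{decay} is proved.
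\end{proof}

\section{Regularity}\label{sec5}

It remains to pass from integral bounds to derivatives. The next lemma follows the scheme of \cite{CSS,HS}, with increments in $x$ as in \cite{IS}. We include the proof because of the field and the coupling between species.

\begin{Lem}\label{boot}
Let $0<\tau\le1$, and suppose that $F\le L$ for $t\in[t_0-\tau,t_0]\subset[0,T)$. Then for all $k$ and $\alpha$,
\[
|\jb v^k\partial^\alpha_{t,x,v}F|\le C\qquad\text{for }t\in[t_0-\tau/4,t_0],
\]
where $C$ is admissible except that it also depends on $\tau$ and $L$.
\end{Lem}

\begin{proof}
In this proof constants may depend on $\tau$ and $L$.

{\bf Step 1. Pointwise decay.}
Given $k$, take $\kappa=\jb{v_0}^{-k}$. By Theorem \ref{main1} and Chebyshev's inequality, the hypothesis of Lemma \ref{lemDG} holds when $|v_0|$ is large. Thus $F\le C_k\jb v^{-k}$ for $t\in[t_0-\tau/2,t_0]$. It follows that
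\begin{equation}\label{two}
Y\cdot AY\approx\jb v^{-3}\big(|Y|^2+|v\times Y|^2\big).
\end{equation}
The lower bound comes from \eqref{ell}. For the upper bound, use $|w\times Y|\le|v\times Y|+|v_*||Y|$ where $|w|\ge\jb v/2$, and the decay of $F_*$ elsewhere.

Write the equation as $\mathcal PF=c_FF$, where
\[
\mathcal P=\partial_t+v\cdot\nabla_x-\nabla\cdot(A\nabla\,\cdot\,)-B\cdot\nabla,\qquad B=-b-\frac emE,\qquad c_F=-\nabla\cdot b .
\]
The coefficients $A,\nabla A,B,c_F$ are linear functions of $F$ that commute with translations. They are bounded by $C\|\jb v^4F\|_{L^\infty}$. So their derivatives and increments are bounded by the corresponding weighted derivatives and increments of $F$.

{\bf Step 2. Weighted linear estimates.}
Call $g$ \emph{rapid} if $\jb v^kg$ is bounded for all $k$. Write $g\in\X^s$ if $\jb v^kg$ is bounded in the Euclidean space $C^s_{t,x,v}$ for all $k$, and let $\X=\bigcup_{s>0}\X^s$. All such bounds are quantitative. Each use of the two statements below shortens the time interval slightly from the left, and for a given $\alpha$ this happens finitely many times.
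\begin{itemize}
\item[(a)] There is $s_0>0$ such that, if $g$ and $\mathcal Pg$ are rapid, then $g\in\X^{s_0}$.
\item[(b)] If $F\in\X$, $g$ is rapid and $\mathcal Pg\in\X$, then $\nabla g,\nabla^2g\in\X$.
\end{itemize}
To prove them near a point $(t_1,x_1,v_1)$, let $O=A(t_1,x_1,v_1)^{1/2}$ and substitute
\[
(t,x,v)\mapsto\big(t_1+r^2t,\ x_1+r^2tv_1+r^3Ox,\ v_1+rOv\big),\qquad r=c\jb{v_1}^{-C}.
\]
This preserves the form of the equation. By \eqref{two}, the new diffusion matrix is uniformly elliptic on the unit cylinder, independently of $v_1$. For large $C$ the new drift is bounded, and in case (b) the new coefficients have bounded H\"older norms. Lemma \ref{Schauder} applies. Returning to the original variables costs a fixed power of $\jb{v_1}$, which proves (a) and (b).

{\bf Step 3. Induction.}
We show that for every $n$,
\begin{equation}\label{ind}
\nabla^i\partial^\beta_{x,v}F\in\X\qquad\text{for }0\le i\le2,\ |\beta|\le n .
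\end{equation}
For $n=0$ this follows from (a) and (b). In general, $\mathcal P\partial^\beta_{x,v}F$ is a sum of terms of three kinds:
\begin{itemize}
\item derivatives of $F$ of order $|\beta|$, from the commutator with $v\cdot\nabla_x$;
\item the term $c_F\partial^\beta_{x,v}F$;
\item derivatives of order at most $|\beta|$ of $A,\nabla A,B,c_F$, multiplied by $\nabla^i\partial^{\beta'}_{x,v}F$ with $i\le2$ and $|\beta'|<|\beta|$.
\end{itemize}

Assume \eqref{ind}, and let $\delta_yg=g(t,x+y,v)-g(t,x,v)$. Suppose that, for some $s\in[0,1]$, the functions $g_{\beta,y}=|y|^{-s}\delta_y\partial^\beta_{x,v}F$ with $|\beta|\le n$ are rapid, uniformly in $0<|y|\le1$. This holds for $s=0$. The factors $\nabla^i\partial^{\beta'}_{x,v}F$ with $|\beta'|<n$ have rapid $x$-derivatives by \eqref{ind}. The commutator of $\mathcal P$ with $\delta_y$ produces increments of the coefficients multiplied by $\nabla^i\partial^\beta_{x,v}F$, $i\le2$. Therefore $\mathcal Pg_{\beta,y}$ is rapid, uniformly in $y$. By (a), $g_{\beta,y}\in\X^{s_0}$ uniformly in $y$. In particular,
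\[
|\delta_y^2\partial^\beta_{x,v}F|\le C_k\jb v^{-k}|y|^{s+s_0}.
\]
By the characterization of H\"older spaces through second differences, we may replace $s$ by $\min\{1,s+s_0/2\}$. After finitely many steps $s=1$. One more application of (a), with $y\to0$, gives $\nabla_x\partial^\beta_{x,v}F\in\X$.

All derivatives of order $n+1$ now belong to $\X$. Hence $\mathcal P\partial^\beta_{x,v}F\in\X$ for $|\beta|=n+1$, and (b) gives \eqref{ind} for $n+1$. Time derivatives are then bounded by using the equation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Since $\mu\le\kappa_0/2$, Theorem \ref{main1} gives, for $1\le t_0<T$ and all $v_0$,
\[
\big|\{F>\kappa_0\}\cap\big([t_0-1,t_0]\times\T^3\times B_2(v_0)\big)\big|\lesssim\jb{v_0}^{-k_0}t_0^{-1}.
\]
By Lemma \ref{lemDG}, there is an admissible $T_*\ge2$ such that $F\le2\kappa_0$ for $T_*-1\le t<T$. For $T_*\le t<T$, Lemma \ref{boot} bounds all weighted derivatives of $F$ on $[t-1/4,t]$, uniformly in $t$. We interpolate these bounds with the weighted $L^1$ decay \eqref{decay} on each set $[t-1/4,t]\times\T^3\times B_1(v_0)$. This gives \eqref{smooth} for $F-\mu$, and the Poisson equation gives it for $E$. Part (1) is proved.

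Under the assumption of (2), $F\le\max\{L,2\kappa_0\}$ on all of $[0,T)$. The same argument then applies on intervals of length $\min\{\tau,1\}$.
\end{proof}

\section{Appendix}

\paragraph{Linear estimates.}
The first result is the velocity averaging lemma of \cite{DLM}, in its local form.

\begin{Lem}\label{aver}
Let $1<p\le2$, let $I$ be a bounded open interval, and let $B_R\subset\R^3$ be a ball. Suppose that $g^l$ and $G^l$ are bounded in $L^p(I\times\T^3\times B_R)$ and $(\partial_t+v\cdot\nabla_x)g^l=\nabla\cdot G^l$. Then, for $\zeta\in C_c^\infty(B_R)$ and $I'\Subset I$, the sequence $\int\zeta g^l\,dv$ is relatively compact in $L^p(I'\times\T^3)$.
\end{Lem}

The next comparison argument goes back to \cite{PP}.

\begin{Lem}\label{Kol}
Let $g\ge0$ be Lipschitz on $[0,\tau]\times\T^3\times\R^3$, $\tau\le1$, compactly supported in $v$, with $g|_{t=0}=0$. If $(\partial_t+v\cdot\nabla_x-\Delta_v)g\le\nabla\cdot B+R$ with $B,R\in L^1$, then
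\[
\|g\|_{L^{15/14}}\le C\big(\|B\|_{L^1}+\|R\|_{L^1}\big).
\]
\end{Lem}

\begin{proof}
The fundamental solution $\Gamma(t,x,v;x',v')$ is a periodized Gaussian, of width $t^{3/2}$ in $x$ and $t^{1/2}$ in $v$. It is positive, so $g$ is bounded by the Duhamel integral of the right-hand side. For $t\le1$,
\[
\|\Gamma\|_{L^p_{x,v}}+\|\nabla_{v'}\Gamma\|_{L^p_{x,v}}\le Ct^{-\frac12-6(1-\frac1p)}
\]
uniformly in $(x',v')$. This function belongs to $L^p(0,1)$ when $p<14/13$. Minkowski's inequality completes the proof.
\end{proof}

We also use the H\"older estimate of \cite{GIMV} and the Schauder estimate of \cite{HS,IM}. They are stated here with Euclidean H\"older norms, which only lowers the exponents.

\begin{Lem}\label{Schauder}
Let $\mathcal C_r=(-r^2,0]\times B_{r^3}\times B_r$. Let $g$ be a smooth solution of
\[
\partial_tg+v\cdot\nabla_xg=\nabla\cdot(A\nabla g)+B\cdot\nabla g+R\quad\text{in }\mathcal C_1,
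\]
where $A$ is symmetric, $\Lambda^{-1}I\le A\le\Lambda I$ and $|B|\le\Lambda$.

(i) There are $s_0,C>0$, depending only on $\Lambda$, such that
\[
\|g\|_{C^{s_0}(\mathcal C_{1/2})}\le C\big(\|g\|_{L^\infty(\mathcal C_1)}+\|R\|_{L^\infty(\mathcal C_1)}\big).
\]

(ii) Suppose also that $A,\nabla A,B$ have $C^s(\mathcal C_1)$ norms at most $\Lambda$, with $0<s<1$. There are $s',C>0$, depending only on $s$ and $\Lambda$, such that
\[
\|(\nabla g,\nabla^2g)\|_{C^{s'}(\mathcal C_{1/2})}\le C\big(\|g\|_{L^\infty(\mathcal C_1)}+\|R\|_{C^s(\mathcal C_1)}\big).
\]
\end{Lem}

Finally, the fractional Hardy inequality \cite{Herbst} states that
\begin{equation}\label{fracH}
\int_{\R^n}|y|^{-s}|g(y)|^2dy\le C_{n,s}\int_{\R^n}|\vartheta|^{s}|\widehat g(\vartheta)|^2d\vartheta,\qquad0<s<n .
\end{equation}

\end{document}
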